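# Factorization with Poles on the Hilbert–Schmidt Group and Soliton Resolution for the KP-I Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an open dense set of finite energy data in $\dot H^{-1/2,0}(\mathbb R^2)$, of any size, we prove that the solution of the KP-I equation splits as $t\to\pm\infty$ into finitely many lumps and a linear wave. The set contains the lump, which is therefore asymptotically stable. The proof uses a family of factorization problems on the Hilbert–Schmidt group.

## 1. Introduction

The Kadomtsev–Petviashvili I (KP-I) equation
$$u_t=K(u):=-u_{xxx}-6uu_x+3\partial_x^{-1}u_{yy}\tag{1.1}$$
describes long waves under strong surface tension. It is globally well-posed [IKT] in the energy space $E$ of real functions with $u,\,u_x,\,\partial_x^{-1}u_y\in L^2(\mathbb R^2)$. Its basic localized travelling waves are the lumps [MZ]
$$Q_{k,\gamma}=2\partial_x^2\log\big(|z|^2+(2\operatorname{Im}k)^{-2}\big),\qquad z=x-2ky+12k^2t+i\gamma .\tag{1.2}$$
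Here $\operatorname{Im}k<0$ and $\gamma\in\mathbb C$. The velocity is $(12|k|^2,12\operatorname{Re}k)$, and it determines $k$.

The soliton resolution conjecture predicts that a generic solution separates into lumps and radiation. Large time asymptotics were derived formally in [MST], and have been proved for small localized data, which carry no lumps [HN], [HIT], [DLP]. For large data, there are local decay results in certain regions of the plane [MMPP], and the lump is known to be orbitally stable [LW]. Scattering of large localized data was recently proved for KP-II [Ch], an equation without lumps. To our knowledge, both soliton resolution for KP-I and the asymptotic stability of a single lump have remained open.

Our goal is to prove these two statements. Let $\mathcal X=\dot H^{-1/2,0}$ be the scale-invariant space with norm
$$\|u\|^2=\iint\frac{|\hat u(\xi,\eta)|^2}{2|\xi|}\,d\xi\, d\eta ,$$
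and let $W(t)$ be the linear group, with symbol $e^{it(\xi^3+3\eta^2/\xi)}$. The space $E\cap\mathcal X$ contains all real Schwartz functions of finite energy. We show in Theorem 4.3 that, for an open dense set of data in $E\cap\mathcal X$,
$$u(t)=\sum_{j=1}^NQ_{k_j,\gamma_j}(t)+W(t)f_\pm+o(1)\qquad(t\to\pm\infty)$$
in $\mathcal X$ and in $L^2$. The same lumps appear at both ends, with no shift in position, and the norms of $f_\pm$ are given by exact formulas. Asymptotic stability of the lump is Corollary 4.4.

We take our method from Li [L]. He integrated the Camassa–Holm equation by splitting an explicitly evolving element of the Hilbert–Schmidt group into a Volterra factor and an orthogonal factor. Here there is one Volterra subgroup for each value of $y$, and we split the Jost operator of the Lax pair in the same way. The Volterra factor turns out to carry the radiation, and the unitary factor carries the lumps.

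The paper is arranged as follows. Section 2 introduces the Volterra subgroups and realizes a potential in $\mathcal X$ as a path in the Hilbert–Schmidt group. Section 3 studies the factorization for large potentials, where poles appear, and shows that generically they are simple. Section 4 applies this to (1.1). A multilinear estimate is proved in the Appendix.

Several ingredients have classical antecedents. The inverse scattering transform for KP-I goes back to [M] and [FA]. Its formulation by triangular factorization of operators is due to Zhou [Z]. The relation (3.6) at a pole was found by Fokas and Ablowitz [FA], and formulas like (3.8) are familiar from the resolvent approach [BPP]. We prove the versions we need, since our potentials have no weighted decay.

## 2. Triangular subalgebras and the Schrödinger propagator

Let $\mathcal H=L^2(\mathbb R;\mathbb C)$ and $P=-i\partial_x$. Let $\mathfrak g$ be the Hilbert–Schmidt operators on $\mathcal H$, with norm $\|\cdot\|_2$, and let $G=GL(\mathcal H)\cap(I+\mathfrak g)$. Put
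$$\alpha_tA=e^{4itP^3}Ae^{-4itP^3},\qquad A[y]=e^{-iyP^2}Ae^{iyP^2}.$$

We write $\tilde u(\xi,y)$ and $\hat u(\xi,\eta)$ for the unitary Fourier transforms in $x$ and in $(x,y)$. Elements of $\mathcal X$ may be complex. Let $\mathcal D$ be the dense subspace on which $\tilde u/\xi$ is bounded with compact support. Let $\mathcal D_0$ consist of the real $u$ with $\tilde u\in C_c^\infty(\{\xi\ne0\})$.

For $u\in\mathcal D$, set
$$V_u(y)=e^{iyP^2}u(\cdot,y)e^{-iyP^2},\qquad X(u)=\int V_u(y)\,dy .$$
In the Fourier representation, $X(u)$ has kernel $\hat u(k-l,l^2-k^2)$. The map $(k,l)\mapsto(\xi,\eta)$ has Jacobian $2|\xi|$, so $X$ extends to a unitary map of $\mathcal X$ onto $\mathfrak g$. Moreover $X(\bar u)=X(u)^*$ and $X(W(t)u)=\alpha_tX(u)$.

For $v=(\xi,\zeta)$, let $T(v)=e^{i(\xi x+2\zeta P)}$. Then $T(v)T(v')=e^{-iv\wedge v'}T(v+v')$, where $v\wedge v'=\xi\zeta'-\zeta\xi'$, and
$$X(u)=\int a_u(v)T(v)\,dv,\qquad a_u(\xi,\zeta)=\frac{\tilde u(\xi,\zeta/\xi)}{\sqrt{2\pi}\,|\xi|},\qquad \|X(u)\|_2^2=\pi\|a_u\|^2_{L^2}.\tag{2.1}$$

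For an interval $J$, let $1_Ju$ be $u$ cut off to $y\in J$. Let $\Pi_J$ and $\Pi^\pm$ be the orthogonal projections of $\mathfrak g$ which correspond under $X$ to the cutoffs $y\in J$ and $\pm\xi>0$. The range $\mathfrak g_J^\pm$ of $\Pi_J\Pi^\pm$ consists of the operators whose coefficient $a_u$ is supported in the cone $\{\pm\xi>0,\ \zeta/\xi\in J\}$. This cone is convex, so $\mathfrak g_J^\pm$ is closed under products.

For $y\in[-\infty,\infty]$, define
$$\mathfrak l_y=\mathfrak g^+_{(-\infty,y)}\oplus\mathfrak g^-_{(y,\infty)},\qquad\mathcal L_y=I+\mathfrak l_y,\qquad \mathcal L_\pm=\mathcal L_{\pm\infty},$$
and let $\Lambda_y$ be the orthogonal projection onto $\mathfrak l_y$.

For finite $y$, the algebra $\mathfrak l_y$ corresponds to the half-plane $\zeta<y\xi$. Thus $A\in\mathfrak l_y$ exactly when the kernel $A[y](x,x')$ vanishes for $x'>x$. Similarly, $\mathfrak l_{\pm\infty}$ consists of the operators whose Fourier kernel is supported in $\pm(k-l)>0$. So each $\mathfrak l_y$ is a copy of the Volterra algebra. In particular $\mathcal L_y$ is a subgroup of $G$, and $\mathfrak l_y^\perp=\mathfrak l_y^*$. Note also that $\mathcal L_+\cap\mathcal L_-=\{I\}$.

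For $u\in\mathcal D$, let $U_u(y)$ solve $U'=iV_uU$ with $U(-\infty)=I$, and put $S(u)=U_u(\infty)$. Then $e^{-iyP^2}U_u(y)$ propagates the equation $i\psi_y+\psi_{xx}+u\psi=0$.

**Proposition 2.1.** *$S$ extends to an entire map $\mathcal X\to G$, with unitary values for real $u$, and*
$$\|S(u)-I-iX(u)\|_2\le C\|u\|^2\qquad(\|u\|\le1).\tag{2.2}$$
*The operator $U_u(y)=S(1_{(-\infty,y)}u)$ is continuous on $\mathcal X\times[-\infty,\infty]$, and $S(1_{(y,y')}u)=U_u(y')U_u(y)^{-1}$.*

*Proof.* By Proposition A and polarization, the terms of the Dyson series extend to $\mathcal X$, and the series converges uniformly on bounded sets. This gives the extension and (2.2). Unitarity and the product rule extend by density. Finally, $S(u)$ is invertible because it is a finite product of factors close to $I$. ∎

The next corollary recovers a potential from its path.

**Corollary 2.2.** *There is $\delta_0>0$ with the following property. Partition $\mathbb R$ into finitely many intervals $J$. Suppose that $\|S(1_{J'}u)-I\|_2\le\delta\le\delta_0$ for every subinterval $J'$ of every $J$. Then $\|1_Ju\|\le2\delta$ for all $J$, and*
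$$\sum_J\|S(1_Ju)-I-iX(1_Ju)\|_2^2\le C\delta^2\|u\|^2 .$$

*Proof.* As $J'$ grows from a point to $J$, the number $r=\|1_{J'}u\|$ grows continuously from $0$. It satisfies $r\le\delta+Cr^2$ while $r\le1$, so $r\le2\delta$. Now use (2.2) and $\sum_J\|1_Ju\|^2=\|u\|^2$. ∎

**Proposition 2.3.** *On a ball about $0$ in $\mathcal X$, we have $S(u)=b_+b_-^{-1}$ with $b_\pm\in\mathcal L_\pm$ holomorphic in $u$. Moreover $U_u(y)b_-\in\mathcal L_y$ for every $y$.*

*Proof.* The first assertion is the inverse function theorem. For the second, let $u\in\mathcal D$ and expand $U_{\varepsilon u}(y)b_-(\varepsilon u)=\sum\varepsilon^nB^{(n)}(y)$, with $B^{(0)}=I$. For $n\ge1$ we have $B^{(n)}(\pm\infty)\in\mathfrak l_{\pm\infty}$. The differential equation therefore gives
$$B^{(n)}(y)=i\Pi^+\!\int_{-\infty}^yV_uB^{(n-1)}ds-i\Pi^-\!\int_y^\infty V_uB^{(n-1)}ds .$$
For $n=1$ this lies in $\mathfrak l_y$ by definition.

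Since $V_u(s)[s]$ is a multiplication operator, $V_u(s)\mathfrak l_s\subset\mathfrak l_s$. Also $\Pi^+\mathfrak l_s\subset\mathfrak l_y$ for $s<y$, and $\Pi^-\mathfrak l_s\subset\mathfrak l_y$ for $s>y$. By induction $B^{(n)}(y)\in\mathfrak l_y$ for all $n\ge1$. Put $\varepsilon=1$ and use density. ∎

**Proposition 2.4.** *If $u\in\mathcal D_0$, then $DS(u)K(u)=\frac d{dt}\big|_{t=0}\alpha_tS(u)$ in $\mathfrak g$.*

*Proof.* Note that $K(u)\in\mathcal D$. Put $\mathcal B=-4\partial_x^3-6u\partial_x-3u_x+3i\partial_x^{-1}u_y$. The Lax identity for (1.1) reads
$$iK(u)=\mathcal B_y+[\mathcal B,i(\partial_x^2+u)].$$
The propagator preserves $H^\infty(\mathbb R)$. For two solutions $\psi_1,\psi_2$ with values in that space, we get $\partial_y\langle\mathcal B\psi_1,\psi_2\rangle=\langle iK(u)\psi_1,\psi_2\rangle$. Since $\mathcal B=4iP^3$ for large $|y|$, integration gives, on $H^\infty$,
$$S^{-1}4iP^3S-4iP^3=i\int U_u^{-1}V_{K(u)}U_u\,dy=S^{-1}DS(u)K(u).$$
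Hence $DS(u)K(u)$ has Fourier kernel $4i(k^3-l^3)(S-I)(k,l)$. This kernel is thus square integrable, and dominated convergence finishes the proof. ∎

We now turn to the factorization used in [L, Theorem 3.1]. Let $R\in G$ be positive. The map $C\mapsto\Lambda_y(RC)$ is positive and invertible on $\mathfrak l_y$. So there is a unique $C\in\mathfrak l_y$ with
$$\Lambda_y(RC)=-\Lambda_y(R-I).\tag{2.3}$$
The operator $(I+C)^*R(I+C)$ is self-adjoint and lies in $I+\mathfrak l_y^*$, so it equals $I$. Hence $b_y(R)=(I+C)^{-1}$ is the unique element of $\mathcal L_y$ with $R=b_y(R)^*b_y(R)$.

**Proposition 2.5.** *The $\mathfrak g$-valued function*
$$C^t_s=\alpha_{-t}\big(b_{6ts}(\alpha_tR)^{-1}\big)-I$$
*extends continuously to the compact set $1\le|t|\le\infty$, $-\infty\le s\le\infty$.*

*Let $J_{s,l}$ be the interval between $l$ and $s-l$. In the Fourier representation, the $l$-th column of $C_s^{+\infty}$ is the projection of the $l$-th column of $R^{-1}-I$ onto $L^2(J_{s,l})$, orthogonal for the inner product $\langle R\,\cdot,\cdot\rangle$. For $C_s^{-\infty}$, the same holds with the complement of $J_{s,l}$.*

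*Proof.* By (2.3),
$$C_s^t=-(\Lambda R\Lambda+1-\Lambda)^{-1}\Lambda(R-I),\qquad \Lambda=\alpha_{-t}\Lambda_{6ts}\alpha_t,$$
where $R$ acts by left multiplication. The inverses are uniformly bounded. So it suffices to extend $\Lambda$ strongly continuously and to identify its limits.

Consider the self-adjoint operator $Y_t=W(-t)\frac y{6t}W(t)$ on $\mathcal X$. We have
$$\widehat{e^{i\tau Y_t}f}(\xi,\eta)=e^{-i\tau\eta/\xi+i\tau^2/(12t\xi)}\hat f\big(\xi,\eta-\tfrac{\tau}{6t}\big).$$
As $|t|\to\infty$, $Y_t$ therefore converges in the strong resolvent sense to multiplication by $-\eta/\xi=k+l$. The limit has no eigenvalues. By monotonicity in $s$,
$$1(Y_{t_n}<s_n)\to1(k+l<s)\quad\text{strongly, whenever }|t_n|\to\infty,\ s_n\to s\in[-\infty,\infty].\tag{2.4}$$
Thus, as $t\to+\infty$, $\Lambda$ tends to the restriction of kernels to $\{(k-l)(k+l-s)<0\}=\{k\in J_{s,l}\}$. As $t\to-\infty$, it tends to the restriction to the complement. ∎

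## 3. Factorization with poles

Let $p_k=1(P<k)$. We call a real $u\in\mathcal X$ *regular* if $p_kS(u)p_k$ is invertible on $\operatorname{Ran}p_k$ for every real $k$. The operator $I+p_k(S-I)p_k$ is norm continuous in $k\in[-\infty,\infty]$, and equals $I$ and $S$ at the two ends. So regularity is an open condition, and the inverses are then uniformly bounded.

The map $C\mapsto\Pi^-(SC)$ on $\mathfrak l_{-\infty}$ acts on the $l$-th column as $p_lSp_l$. For regular $u$ we can therefore solve $\Pi^-(SC)=-\Pi^-(S-I)$. With $b_-=I+C$, this gives the unique factorization (cf. [GK])
$$S(u)=b_+b_-^{-1},\qquad b_\pm\in\mathcal L_\pm ,$$
whose factors depend analytically on $S$. Define the Jost operator $B_y$, and its companions, by
$$B_y=U_u(y)b_-,\qquad\beta(y)=B_y[y],\qquad R=b_\pm^*b_\pm=B_y^*B_y .$$

For small $u$, Proposition 2.3 says that $B_y=b_y(R)$. For large $u$, $B_y$ need not be triangular. To measure the failure, put $\sigma(I)=\sigma^\dagger(I)=1$ and, for $A\in\mathfrak g$,
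$$\sigma(A)(x;k)=\int A(x,x')e^{ik(x'-x)}dx',\qquad\sigma^\dagger(A)(x;k)=\int A(x',x)e^{ik(x-x')}dx' .$$
Let $H^2$ be the $\mathcal H$-valued Hardy space of the lower half-plane $\mathbb C_-$. By the Paley–Wiener theorem,
$$A\in\mathfrak l_0\iff\sigma(A)\in H^2\iff\sigma^\dagger(A)\in H^2 .$$

For $A\in\mathfrak l_0$ and $\operatorname{Im}k\le0$, the operator $A^k=e^{-ikx}Ae^{ikx}$ has kernel $A(x,x')e^{ik(x'-x)}$. The map $A\mapsto A^k$ is a contractive homomorphism of $\mathfrak l_0$, and we extend it to $\mathcal L_0$. For $A'\in\mathfrak g$ and real $k$, we have $\sigma(AA')=A^k\sigma(A')$ and $\sigma^\dagger(A'A)=(A^k)^{\mathsf T}\sigma^\dagger(A')$, where $\mathsf T$ denotes the transpose.

The Jost functions are
$$\mu(y;k)=\sigma(\beta(y)),\quad\nu(y;k)=\sigma^\dagger(\beta(y)^{-1}),\quad\psi=e^{ikx-ik^2y}\mu,\quad\psi^\dagger=e^{-ikx+ik^2y}\nu .$$

We shall use the following fact from [GS]. Let $F(k)$ be a holomorphic Hilbert–Schmidt family on a domain, with $I-F$ invertible somewhere. Then $(I-F)^{-1}$ is meromorphic, and its poles are the zeros of the regularized determinant $\det_2(I-F)$. A zero is simple if and only if the pole is simple and has a residue of rank one.

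**Proposition 3.1.** *Let $u$ be regular. Then $\mu(y;\cdot)-1$ and $\nu(y;\cdot)-1$ continue to $\mathcal H$-valued meromorphic functions on $\mathbb C_-$. Their poles lie in a finite set independent of $y$. After subtraction of their principal parts, they belong to $H^2$.*

*Proof.* *Step 1: reduction to a difference equation.* Choose $-\infty=y_0<y_1<\dots<y_{n+1}=\infty$ so that each $u_j=1_{(y_{j-1},y_j)}u$ lies in the ball of Proposition 2.3. The same points serve for all nearby $u$. Put
$$b^j_y=U_{u_j}(y)b_-(u_j)\in\mathcal L_y,\qquad I+A_j=(b^{j+1}_{y_j})^{-1}b^j_{y_j}\in\mathcal L_{y_j}.$$
On $[y_{j-1},y_j]$ we have $B_y=b_y^jZ_j$ with $Z_j\in G$ constant, and
$$Z_{j+1}=(I+A_j)Z_j,\qquad Z_1\in\mathcal L_-,\qquad Z_{n+1}\in\mathcal L_+ .\tag{3.1}$$
Any further point $y$ can be *inserted* among the $y_j$ by using the same path $b^j$ on both sides of it. The corresponding $A$ is then zero.

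For $\operatorname{Im}k\le0$, define operators on $\mathcal H^n$ by
$$A(k)=\operatorname{diag}\big(A_j[y_j]^k\big),\qquad\Gamma^0_{jm}(k)=e^{-i(y_j-y_m)(P^2+2kP)}(1_{j>m}-p_0).$$
The entries of $\Gamma^0$ are contractions, strongly continuous in $k$ and holomorphic in $\mathbb C_-$. Hence
$$d(k)={\det}_2\big(I-\Gamma^0(k)A(k)\big)$$
is continuous in $(k,u)$, and holomorphic for $k\in\mathbb C_-$. It does not change when points are inserted.

*Step 2: large $k$.* As $\operatorname{Im}k\to-\infty$, $A(k)\to0$ uniformly in $\operatorname{Re}k$. The set $\{A(i\tau):\tau\le0\}$ is precompact. Hence, uniformly in $\operatorname{Im}k$, we have $p_0A(k)\to0$ as $\operatorname{Re}k\to-\infty$, and $(I-p_0)A(k)\to0$ as $\operatorname{Re}k\to+\infty$.

In the first case, $I-\Gamma^0A$ approaches a lower triangular matrix with identity diagonal. In the second, it approaches an upper triangular matrix with diagonal entries $I+A_j[y_j]^k$, whose inverses are uniformly bounded. So there is $\rho$ such that $(I-\Gamma^0A)^{-1}$ exists and is bounded for $|k|\ge\rho$. The same $\rho$ works in a neighbourhood of $u$. Neither the definition of $d$ nor this step requires regularity.

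*Step 3: real $k$.* Consider the problem
$$\phi_{j+1}=(I+A_j)\phi_j+h_j\quad(1\le j\le n),\qquad(I-p_k)\phi_1=0,\qquad p_k\phi_{n+1}=0 .$$
It is equivalent to $\phi_j=\sum_m(1_{j>m}-p_k)(A_m\phi_m+h_m)$.

The group $\mathcal L_-$ preserves $\operatorname{Ran}p_k$, and $\mathcal L_+$ preserves $\ker p_k$. Passing to the unknowns $Z_j^{-1}\phi_j$, we find the unique solution
$$\phi_j=\sum_mZ_j(1_{j>m}-p_k)Z_{m+1}^{-1}h_m.$$
Now conjugate the $j$-th component by the unitary operator $F_j=e^{-iy_j(P^2+2kP)}e^{-ikx}$. We conclude that $I-\Gamma^0A$ is invertible, and that $\Gamma=(I-\Gamma^0A)^{-1}\Gamma^0$ satisfies
$$\Gamma_{jm}(k)=F_jZ_j(1_{j>m}-p_k)Z_{m+1}^{-1}F_m^{-1}\qquad(k\in\mathbb R).\tag{3.2}$$
So $d$ has finitely many zeros, none of them real. The function $\Gamma$ is meromorphic in $\mathbb C_-$, strongly continuous up to $\mathbb R$, and bounded away from these zeros. We record that
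$$(I-\Gamma^0A)^{-1}=I+\Gamma A .\tag{3.3}$$

*Step 4: the Jost functions.* From (3.1),
$$\begin{aligned}Z_j-I&=\Pi^+\sum_{m<j}A_mZ_m-\Pi^-\sum_{m\ge j}A_mZ_m,\\ Z_{j+1}^{-1}-I&=\Pi^-\sum_{m>j}Z_{m+1}^{-1}A_m-\Pi^+\sum_{m\le j}Z_{m+1}^{-1}A_m .\end{aligned}\tag{3.4}$$
Put
$$q_j=\sigma(Z_j[y_j])-1,\quad q_j^\dagger=\sigma^\dagger(Z_{j+1}^{-1}[y_j])-1,\quad a_j=\sigma(A_j[y_j]),\quad a_j^\dagger=\sigma^\dagger(A_j[y_j]).$$
For $A'\in\mathfrak g$, the vector $\sigma(A'[y_j])(k)$ is $\sqrt{2\pi}F_j$ applied to the $k$-th Fourier column of $A'$. On this column, $\Pi^-$ acts as $p_k$. The first line of (3.4) thus reads $q=\Gamma^0(Aq+a)$. The second line, read by rows, is the transposed equation for $q^\dagger$. Hence $q=\Gamma a$ and $q^\dagger=\Gamma^{\mathsf T}a^\dagger$, where $a_j,a_j^\dagger\in H^2$.

Finally, let $g_j=b^j_{y_j}[y_j]$ and $g_j'=(b^{j+1}_{y_j})^{-1}[y_j]$, both in $\mathcal L_0$. Then
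$$\mu(y_j)=\sigma(g_j)+g_j^k(\Gamma a)_j,\qquad\nu(y_j)=\sigma^\dagger(g_j')+\big((g_j')^k\big)^{\mathsf T}(\Gamma^{\mathsf T}a^\dagger)_j .\tag{3.5}$$
This proves the assertion at the $y_j$. Insertion gives it at every $y$. ∎

We call $u$ *generic* if it is regular and, for every $y$, all poles of $\mu(y;\cdot)$ and $\nu(y;\cdot)$ in $\mathbb C_-$ are simple. Let $\mathcal G$ be the set of generic potentials.

**Theorem 3.2.** *(a) A regular $u$ is generic if and only if the zeros $k_1,\dots,k_N$ of $d$ are simple. The set $\mathcal G$ is open in the real subspace of $\mathcal X$, and $N$ is locally constant on it.*

*(b) Let $u\in\mathcal G$. For every $y$, the poles of $\mu$ and of $\nu$ are exactly the $k_j$. There are constants $\gamma_j\in\mathbb C$, independent of $y$, such that in $L^2_{\rm loc}(dx)$*
$$\psi=\Phi_j\Big(\frac1{k-k_j}+\gamma_j\Big)+O(k-k_j),\qquad\psi^\dagger=\Phi_j^\dagger\Big(\frac1{k-k_j}-\gamma_j\Big)+O(k-k_j).\tag{3.6}$$

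*(c) Locally on $\mathcal G$, the numbers $k_j$ and $\gamma_j$ are real analytic in $u$. So is the $H^2$-valued function $\theta\,(\mu(y)-1)$, where $\theta(k)=\prod_j\frac{k-k_j}{k-i}$.*

*Proof.* Put $\widetilde\Gamma_{jm}=g_j^k\,\Gamma_{jm}\,(g_m')^k$. The outer factors are holomorphic and invertible. By (3.2),
$$\widetilde\Gamma_{jm}(k)=F_jB_{y_j}(1_{j>m}-p_k)B_{y_m}^{-1}F_m^{-1}\qquad(k\in\mathbb R).\tag{3.7}$$

Write $(f,h)=\int fh\,dx$. For compactly supported $f,h\in\mathcal H$, set
$$\Xi_{jm}(k)=e^{-ik^2(y_j-y_m)}\big(e^{ikx}f,\ \widetilde\Gamma_{jm}(k)e^{-ikx}h\big).$$
On the real axis this equals $\big(f,\beta(y_j)e^{-i(y_j-y_m)P^2}(1_{j>m}-p_k)\beta(y_m)^{-1}h\big)$, in which $k$ enters only through $p_k$. By Plancherel's theorem it is absolutely continuous there, and
$$\Xi_{jm}'(k)=-\frac1{2\pi}\big(f,\psi(y_j;k)\big)\big(h,\psi^\dagger(y_m;k)\big).\tag{3.8}$$

The right side is holomorphic just below $\mathbb R$ and attains its boundary values in $L^1_{\rm loc}$. A primitive of it is therefore continuous up to $\mathbb R$, where it differs from $\Xi_{jm}$ by a constant. By the reflection principle, (3.8) holds throughout $\mathbb C_-$.

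(a) Let $u$ be generic and $d(k_0)=0$. By (3.3), $\widetilde\Gamma$ has a pole at $k_0$. The right side of (3.8) has a pole of order at most two. Its coefficient of order two, viewed as a block kernel, has rank at most one. So $\widetilde\Gamma$ has a simple pole with a residue of rank one. By (3.3) the same holds for $(I-\Gamma^0A)^{-1}$, and $k_0$ is a simple zero.

The converse follows from (3.5) and insertion. The last two claims follow from Steps 2 and 3 above and Rouché's theorem.

(b) At a simple zero $k_0$, expand the $n$-tuples
$$(\psi(y_j))_j=\frac{\Phi}{k-k_0}+\Psi+\cdots,\qquad(\psi^\dagger(y_j))_j=\frac{\Phi^\dagger}{k-k_0}+\Psi^\dagger+\cdots.$$
Since $\widetilde\Gamma$ has a pole, (3.8) gives $\Phi\otimes\Phi^\dagger\ne0$. Since a derivative has no residue, it also gives
$$\Phi\otimes\Psi^\dagger+\Psi\otimes\Phi^\dagger=0 .$$
Hence $\Psi=\gamma\Phi$ and $\Psi^\dagger=-\gamma\Phi^\dagger$ for a single number $\gamma$. Inserting a point does not change $\gamma$, so (3.6) holds for all $y$.

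If the residue of $\psi(y)$ vanished, (3.6) would give $\mu(y;k_0)=0$. This is impossible because $\mu-1\in\mathcal H$. The same argument applies to $\psi^\dagger$.

(c) The determinant $d$ and the right side of (3.5) are holomorphic in $u$ on a complex neighbourhood. Hence so are the simple zeros $k_j$. By Steps 2 and 3 and the maximum principle, $\theta\Gamma$ is bounded on $\mathbb C_-$, uniformly for such $u$. Thus $\theta(\mu-1)$ is bounded in $H^2$ and pointwise holomorphic in $u$, so it is holomorphic with values in $H^2$. Finally, $\gamma_j$ is the ratio of two Laurent coefficients of $(f,\psi)$, for any test function with $(f,\Phi_j)\neq0$. ∎

**Proposition 3.3.** *For each $u\in\mathcal D_0$ there is a finite-dimensional real subspace of $\mathcal D_0$ such that $u+h\in\mathcal G$ for almost every small $h$ in it.*

*Proof.* For $v\in\mathcal D$ and $k\in\mathbb C$, define $v^k$ by $\widetilde{v^k}=e^{2ik\xi y}\tilde v$. This is entire in $k$. For real $k$ we have $U_{v^k}=e^{-ikx}U_ve^{ikx}$. Put
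$$\mathcal T(k,v)=p_0S(v^k)p_0\quad\text{on }\operatorname{Ran}p_0 .$$
A real $v$ is regular exactly when $\mathcal T(k,v)$ is invertible for all real $k$. In that case $b_-p_kb_-^{-1}=(p_kSp_k)^{-1}p_kS$, and (3.7) becomes
$$\widetilde\Gamma_{jm}=e^{-iy_j(P^2+2kP)}U_{v^k}(y_j)\big(1_{j>m}-\mathcal T^{-1}p_0S(v^k)\big)U_{v^k}(y_m)^{-1}e^{iy_m(P^2+2kP)} .$$
Tested against functions with compactly supported Fourier transform, this identity continues to $\mathbb C_-$. So a zero of $d$ is simple whenever $\mathcal T^{-1}$ has there a simple pole with a residue of rank one.

Choose $\rho$ so large that, for all real $v$ near $u$ and $|k|\ge\rho$, we have $d(k)\neq0$ if $\operatorname{Im}k\le0$, and $\mathcal T(k,v)$ is invertible if $k$ is real. The entire family $\mathcal T(\cdot,u)$ is singular at only finitely many points of $|k|\le\rho$. Let $k_0$ be one of them. Let $\phi_1,\dots,\phi_r$ and $\chi_1,\dots,\chi_r$ be orthonormal bases of the kernel and of the orthogonal complement of the range.

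Choose $L$ with $u=0$ for $y\ge L$, and take $h\in\mathcal D_0$ supported in $y>L$. Then $S((u+h)^k)=S(h^k)S(u^k)$. Near $(k_0,0)$, the Schur complement reduces $\mathcal T(k,u+h)$ to an $r\times r$ matrix $M(k,h)$. It is holomorphic in $k$ and smooth in $h$, and
$$\partial_hM(k_0,0)h=\Big(i\big\langle X(h^{k_0})S(u^{k_0})\phi_m,\chi_j\big\rangle\Big)_{j,m}.$$

We claim that this real-linear map is onto $\mathbb C^{r\times r}$. Since $S(u^{k_0})\phi_m\in\ker p_0$ and $\chi_j\in\operatorname{Ran}p_0$, only the part of $h^{k_0}$ with $\xi<0$ contributes. The partial Fourier transform of that part is an arbitrary element of $C_c^\infty(\{\xi<0,\ y>L\})$. So the range is a complex subspace.

If it were proper, there would be a nonzero finite rank operator $Z=(I-p_0)Zp_0$ orthogonal to $\mathfrak g^+_{(L,\infty)}$. Then $Z\in\mathfrak g^+_{(-\infty,L)}\subset\mathfrak l_L$. For almost every $x'$, the function $Z[L](\cdot,x')$ would have only positive frequencies and vanish on a half-line. By the theorem of F. and M. Riesz it would be zero, a contradiction.

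We may therefore choose one finite-dimensional space of $h$ on which all the maps $M$ are submersions in $h$ near their points $(k_0,0)$. The matrices of corank $c$ form a complex submanifold of complex codimension $c^2$. By the parametric transversality theorem, for almost every small $h$, both $M(\cdot,h)$ and its restriction to real $k$ are transversal to all these submanifolds.

By counting dimensions, $M(k,h)$ is then invertible for real $k$. For complex $k$ it meets only the matrices of corank one, and does so transversally, so $\det M(\cdot,h)$ has simple zeros. Away from the points $k_0$, the operator $\mathcal T$ stays invertible on $|k|\le\rho$. Hence $u+h$ is regular, and Theorem 3.2(a) gives $u+h\in\mathcal G$. ∎

Next we compute the Jost operator of the lump (1.2). Put $c=-1/(2\operatorname{Im}k)$ and $\Delta=|z|^2+c^2$, and set
$$\mathsf M_k=\begin{pmatrix}iz&(k-\bar k)^{-1}\\(\bar k-k)^{-1}&i\bar z\end{pmatrix},\qquad\binom{\varphi}{\chi}=-\mathsf M_k^{-1}\binom11=\frac i\Delta\binom{\bar z-c}{z+c}.\tag{3.9}$$
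The matrix $\Delta^{-1/2}\mathsf M_k$ is unitary.

**Proposition 3.4.** *At each time, $Q=Q_{k,\gamma}$ belongs to $\mathcal G\cap E$, and*
$$U_Q(y)[y]=I+\varphi\,(P-k)^{-1}+\chi\,(P-\bar k)^{-1},\qquad S(Q)=I .\tag{3.10}$$
*At $t=0$ its data are $N=1$ and $(k_1,\gamma_1)=(k,\gamma)$.*

*Proof.* That $Q\in E$ is clear from (1.2). We have $|\tilde Q(\xi,y)|=C|\xi|e^{-s(y)|\xi|}$, where $s(y)=((\operatorname{Im}z)^2+c^2)^{1/2}$ is comparable to $1+|y|$. So the truncations of $\tilde Q$ to large compact sets define elements of $\mathcal D$ which converge to $Q$ in both $\mathcal X$ and $L^1_yL^\infty_x$. Hence $U_Q$ is the ordinary solution of $U'=iV_QU$ with $U(-\infty)=I$.

Direct differentiation gives
$$Q=-2i(\varphi+\chi)_x,\qquad(i\partial_y+\partial_x^2+2ik\partial_x+Q)\varphi=0,\qquad(i\partial_y+\partial_x^2+2i\bar k\partial_x+Q)\chi=0 .$$
Thus the operator on the right of the first formula in (3.10) maps free Schrödinger solutions to solutions with potential $Q$. It tends to $I$ in $I+\mathfrak g$ as $y\to\pm\infty$. This proves (3.10).

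In particular $b_\pm=I$ and $\beta$ is unitary. Hence
$$\mu(\lambda)=1+\frac{\varphi}{\lambda-k}+\frac{\chi}{\lambda-\bar k},\qquad \nu(\lambda)=\overline{\mu(\bar\lambda)},$$
and $Q$ is generic. At $t=0$, the first row of the system in (3.9) is the relation (3.6) with constant $\gamma$. ∎

## 4. Resolution of KP-I solutions into lumps

We use two known results. First, $E$ embeds in $L^6$ (see [BS]). Second, by [IKT, Theorem 1.1], the solution map for smooth data extends continuously to a map $E\to C([-T,T];E)$ for every $T$, and it conserves the $L^2$ norm and the energy. By the solution of (1.1) we mean this one. It is bounded in $E$, by the conservation laws and the embedding.

**Proposition 4.1.** *If $u_0\in E\cap\mathcal X$, then $u\in C(\mathbb R;\mathcal X)$ and $S(u(t))=\alpha_tS(u_0)$. If moreover $u_0\in\mathcal G$, then $u(t)\in\mathcal G$ for all $t$, and*
$$R(t)=\alpha_tR,\qquad k_j(t)=k_j,\qquad\gamma_j(t)=\gamma_j-12ik_j^2t .\tag{4.1}$$

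*Proof.* The Hilbert transform in $x$ is bounded on $L^3$, so
$$\|\partial_x(u^2)\|^2\le C\|uu_x\|_{L^{3/2}}\|u^2\|_{L^3}\le C\|u_x\|_{L^2}\|u\|_{L^6}^3 .$$
Thus $u\mapsto\partial_x(u^2)$ is continuous from $E$ to $\mathcal X$, and Duhamel's formula gives $u\in C(\mathbb R;\mathcal X)$.

Let $v_n=\mathcal P_nu$, where $\mathcal P_n$ is the Fourier cutoff to $\{1/n\le|\xi|\le n,\ |\eta|\le n\}$. Then $v_n\in C^1(\mathbb R;\mathcal X)$ and
$$\partial_tv_n=K(v_n)+e_n,\qquad e_n=3\partial_x(v_n^2)-3\mathcal P_n\partial_x(u^2).\tag{4.2}$$
Locally uniformly in $t$, we have $v_n\to u$ and $e_n\to0$ in $\mathcal X$.

Each $v_n(t)$ can be approximated in the Sobolev space $H^2(\mathbb R^2)$ by $v\in\mathcal D_0$ with $\xi$-support in a fixed compact set away from $0$. Then $v\to v_n(t)$ and $K(v)\to K(v_n(t))$ in $\mathcal X$. The generator of $\alpha_t$ is closed, so Proposition 2.4 holds at $v_n(t)$. Therefore
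$$\partial_t\big(\alpha_{-t}S(v_n)\big)=\alpha_{-t}\big(DS(v_n)e_n\big)\to0 ,$$
which gives $S(u(t))=\alpha_tS(u_0)$. Since $\alpha_t$ fixes $p_k$ and preserves $\mathcal L_\pm$, regularity persists and $b_\pm(t)=\alpha_tb_\pm$.

Now let $v\in\mathcal G\cap\mathcal D_0$, and let a dot denote the derivative at $v$ in the direction $K(v)$. By Proposition 2.4 and the chain rule, $\dot b_-=\frac d{dt}\big|_{t=0}\alpha_tb_-$. For $y$ below the support of $v$ we have $\beta(y)=b_-[y]$. Hence, in the sense of distributions in $x$,
$$\dot\psi=(-4\partial_x^3-4ik^3)\psi$$
for almost every real $k$. By Theorem 3.2(c), this also holds in $\mathbb C_-$.

Insert (3.6), recalling that $\Phi_j\ne0$. The terms of order $-2$ give $\dot k_j=0$. The terms of orders $-1$ and $0$ then give $\dot\gamma_j=-12ik_j^2$. By approximation, both identities hold at $v_n(t)$ whenever it is generic. Integrating along (4.2) and letting $n\to\infty$, we get (4.1) on the maximal open interval about $0$ on which $u(t)\in\mathcal G$.

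At a finite endpoint of that interval, $u$ would be regular. By Rouché's theorem the zeros of $d$ would still be $k_1,\dots,k_N$, each simple, so $u$ would be generic there. Hence the interval is $\mathbb R$. ∎

From now on, fix $u_0\in\mathcal G\cap E$ with data $b_\pm,R,k_j,\gamma_j$. Put $Q_j=Q_{k_j,\gamma_j}$, and for $J=(y,y')$ put
$$D_J(t)=b_{y'}(\alpha_tR)\,b_y(\alpha_tR)^{-1}-I .$$

**Proposition 4.2.** *As $|t|\to\infty$, uniformly over all intervals $J$,*
$$S(1_Ju(t))-I=D_J(t)+\sum_{j=1}^N\big(S(1_JQ_j(t))-I\big)+o(1)\quad\text{in }\mathfrak g .\tag{4.3}$$

*Proof.* Fix $(y,t)$, and let $\beta=\beta(y)$ belong to $u(t)$. Write $\beta'=(\beta^*)^{-1}$, $\Lambda=\Lambda_0$, and $b=b_y(\alpha_tR)[y]\in\mathcal L_0$. Since $\beta^*\beta=b^*b$, we have the factorization
$$\beta=\omega\,b,\qquad\omega=\beta b^{-1}=\beta'b^*\ \text{ unitary}.$$
We shall show that $\omega$ is asymptotically built from the operators (3.10). Below, $\varepsilon$ denotes quantities which tend to $0$ as $|t|\to\infty$, uniformly in $x$ and $y$.

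*Step 1: the equations at the poles.* Put $k_{N+j}=\bar k_j$, and $r_a=(P-k_a)^{-1}$ for $1\le a\le2N$. The function $\sigma(\beta')(k)=\overline{\nu(\bar k)}$ is meromorphic in the upper half-plane. Let $\varphi_j\in\mathcal H$ be the residue of $\sigma(\beta)$ at $k_j$, and $\varphi_{N+j}$ that of $\sigma(\beta')$ at $\bar k_j$. Write $\varphi=(\varphi_1,\dots,\varphi_{2N})$. By Proposition 3.1,
$$(1-\Lambda)(\beta-I)=\sum_{a\le N}\varphi_ar_a,\qquad\Lambda(\beta'-I)=\sum_{a>N}\varphi_ar_a .$$
As $b^{-1}$ is lower triangular and $b^*$ is upper triangular, the two expressions for $\omega$ give
$$\omega-I=(1-\Lambda)\sum_{a\le N}\varphi_ar_ab^{-1}+\Lambda\sum_{a>N}\varphi_ar_ab^* .\tag{4.4}$$

For $A\in\mathfrak g$, put $\ell_j(A)=\sigma(\Lambda A)(\cdot\,;k_j)$ and $\ell_{N+j}(A)=\sigma((1-\Lambda)A)(\cdot\,;\bar k_j)$. Each of these has the form $\int A(x,x')e(x'-x)\,dx'$ with a fixed $e\in L^2$. Let $z_j$ be the variable $z$ of (1.2) for $Q_j$. By (4.1), the relations (3.6) become
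$$\begin{aligned}&1+iz_j\varphi_j+\sum_{m\le N,\ m\ne j}\frac{\varphi_m}{k_j-k_m}+\ell_j(\beta-I)=0,\\&1+i\bar z_j\varphi_{N+j}+\sum_{m\le N,\ m\ne j}\frac{\varphi_{N+m}}{\bar k_j-\bar k_m}+\ell_{N+j}(\beta'-I)=0 .\end{aligned}\tag{4.5}$$

*Step 2: the radiation drops out.* Let $|A|(x)$ be the $L^2$ norm of the row $A(x,\cdot)$. The projections $\Lambda$ and $1-\Lambda$ do not increase it, and $|\ell_a(A)(x)|\le C|A|(x)$.

For $f,e\in\mathcal H$ we have
$$\sup_{x,y}\big|\langle e^{4itP^3-iyP^2}f,\ e(\cdot-x)\rangle\big|\to0\qquad(|t|\to\infty).$$
Indeed, the phase has third derivative $24t$, so van der Corput's lemma applies when $\hat f,\hat e\in C_c^\infty$. The general case follows by density.

Let $A$ be $b^{\pm1}-I$ or the adjoint of one of these. By Proposition 2.5, $A=(\alpha_tA')[y]$ with $A'$ in a fixed compact subset of $\mathfrak g$. Approximating this set by finitely many finite rank operators, we obtain
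$$\sup_x|r_aA|(x)\le\varepsilon,\qquad\|\ell_a(A)\|_{L^2_x}\le\varepsilon .\tag{4.6}$$
By (4.4) and (4.6),
$$\Big|\omega-I-\sum_a\varphi_ar_a\Big|(x)\le\varepsilon|\varphi(x)|,\qquad|(\omega-I)A|(x)\le\varepsilon|\varphi(x)| .\tag{4.7}$$

Substitute $\beta-I=(\omega-I)+(b-I)+(\omega-I)(b-I)$ into (4.5), and do likewise with $\beta'=\omega(b^*)^{-1}$. Note that $\ell_a(\varphi_{a'}r_{a'})$ equals $\varphi_{a'}/(k_a-k_{a'})$ if $k_a$ and $k_{a'}$ lie in opposite half-planes, and is zero otherwise. We get, for almost every $x$,
$$\mathsf M\varphi=-\mathbf 1+\varrho+O(\varepsilon|\varphi|),\qquad\|\varrho\|_{L^2_x}\le\varepsilon .\tag{4.8}$$
Here $\mathbf 1=(1,\dots,1)$. The matrix $\mathsf M$ has diagonal entries $iz_j$ and $i\bar z_j$, and off-diagonal entries $(k_a-k_{a'})^{-1}$.

*Step 3: the lumps separate.* Group the indices in pairs $(j,N+j)$, and write $\mathsf M=\mathsf M^0+\mathsf C$. Here $\mathsf M^0$ is block diagonal with the blocks $\mathsf M_{k_j}$ of (3.9), and $\mathsf C$ is constant with zero diagonal blocks.

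The functions $w_j=\|\mathsf M_{k_j}^{-1}\|=\Delta_j^{-1/2}$ are bounded in $L^2_x\cap L^\infty_x$, uniformly in $(y,t)$. The number $|z_j|$ is comparable to the distance from $(x,y)$ to the centre of $Q_j(t)$, and the velocities are distinct. So for large $|t|$,
$$w_jw_m\le C|t|^{-1}(w_j+w_m)\qquad(j\ne m).$$

Put $\mathsf N=(\mathsf M^0)^{-1}\mathsf C$ and $\varphi^0=-(\mathsf M^0)^{-1}\mathbf 1$. Both $\|\mathsf N^2\|$ and $|\mathsf N\varphi^0|$ are at most $C\sum_{j\ne m}w_jw_m$. Hence $(I+\mathsf N)^{-1}$ is uniformly bounded for large $|t|$, and (4.8) gives
$$|\varphi-\varphi^0|\le C\big(|\mathsf N\varphi^0|+|\varrho|+\varepsilon|\varphi^0|\big).$$
So $\|\varphi-\varphi^0\|_{L^2_x}\le\varepsilon$. Let $\Omega_y=e^{iyP^2}\omega e^{-iyP^2}$. By (4.7) and (3.10),
$$\Omega_y=I+\sum_j\big(U_{Q_j(t)}(y)-I\big)+o(1)\quad\text{in }\mathfrak g,\tag{4.9}$$
uniformly in $y$. By continuity, this includes $y=\pm\infty$.

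*Step 4: the cross terms vanish.* For $J=(y,y')$,
$$S(1_Ju(t))=B_{y'}B_y^{-1}=\Omega_{y'}(I+D_J(t))\Omega_y^* .$$
Put $\tau_0=e^{4itP^3}$ and $\tau_j=\exp\big(12it(\operatorname{Re}k_j\,P^2-|k_j|^2P)\big)$. Translation of the potential gives
$$U_{Q_j(t)}(y)=\tau_j\,U_{Q_j(0)}(y-12t\operatorname{Re}k_j)\,\tau_j^{-1}.$$
Together with Proposition 2.5, this shows that there is a compact set $\mathcal C=\mathcal C^*\subset\mathfrak g$ with $D_J(t)\in\tau_0\mathcal C\tau_0^{-1}$ and $U_{Q_j(t)}(y)-I\in\tau_j\mathcal C\tau_j^{-1}$.

For $0\le j\ne m\le N$, we have $\tau_j^{-1}\tau_m\to0$ weakly, by the Riemann–Lebesgue lemma. Hence $A\tau_j^{-1}\tau_mA'\to0$ in $\mathfrak g$, uniformly for $A,A'\in\mathcal C$. Insert (4.9) and expand the product. Every term involving two different indices is $o(1)$, and the remaining terms give (4.3). ∎

**Theorem 4.3.** *The set $\mathcal G\cap E$ is open and dense in $E\cap\mathcal X$. For every $u_0$ in this set there are $f_\pm\in E\cap\mathcal X$ such that*
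$$u(t)-\sum_{j=1}^NQ_{k_j,\gamma_j}(t)-W(t)f_\pm\to0\qquad(t\to\pm\infty)\tag{4.10}$$
*in $\mathcal X$, and in $L^p(\mathbb R^2)$ for $2\le p<6$. Here $N\ge0$, and the lumps have distinct velocities. Moreover,*
$$\|f_+\|^2=\|b_+-I\|_2^2+\|b_--I\|_2^2,\qquad\|f_-\|^2=\|b_+^{-1}-I\|_2^2+\|b_-^{-1}-I\|_2^2 .\tag{4.11}$$

*Proof.* Openness is Theorem 3.2(a). Density follows from Proposition 3.3, because $\mathcal D_0$ is dense in $E\cap\mathcal X$.

Let $J=(6ts,6ts')$ be an interval. Since $(I+C_{s'}^t)^*R(I+C_{s'}^t)=I$,
$$\alpha_{-t}D_J(t)=(I+C^t_{s'})^*R\,(C^t_s-C^t_{s'}),\qquad\|D_J(t)\|_2=\|R^{1/2}(C_s^t-C^t_{s'})\|_2 .\tag{4.12}$$

Fix the sign of $t$ and a small $\delta>0$. Choose finitely many points $s_m$ such that $R^{1/2}C_s^{\pm\infty}$ oscillates by less than $\delta$ on each interval they cut out. Choose finitely many points $\eta_m$ such that $\|S(1_{J'}Q_j(0))-I\|_2<\delta$ for all $j$, whenever the interval $J'$ contains no $\eta_m$ in its interior.

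Partition the $y$-axis by the points
$$6ts_m\qquad\text{and}\qquad12t\operatorname{Re}k_j+\eta_m .$$
For large $|t|$, their number and order do not depend on $t$. After division by $6t$ they converge.

By (4.3), (4.12) and Proposition 2.5, Corollary 2.2 applies to $u(t)$ on this partition for large $|t|$, with $(N+2)\delta$ in place of $\delta$. Using one fixed $\delta$, we see that $\|u(t)\|$ is bounded. The corollary also applies to each $Q_j(t)$. So with $v(t)=u(t)-\sum_jQ_j(t)$, formula (4.3) yields
$$\Big(\sum_J\|D_J(t)-iX(1_Jv(t))\|_2^2\Big)^{1/2}\le C\delta+o(1),\tag{4.13}$$
with $C$ independent of $\delta$.

Apply $\Pi_J$ to the term indexed by $J$, and add, using orthogonality. This gives
$$\Big\|iX(W(-t)v(t))-\sum_J(\alpha_{-t}\Pi_J\alpha_t)\big(\alpha_{-t}D_J(t)\big)\Big\|_2\le C\delta+o(1).$$
Each term of the finite sum converges, by (2.4), (4.12) and Proposition 2.5. As $\delta$ is arbitrary, $W(-t)v(t)$ is Cauchy in $\mathcal X$. This proves (4.10) in $\mathcal X$.

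Since $v(t)$ is bounded in $E$ and $W(t)$ is isometric on $E$, we have $f_\pm\in E$. The inequality $\|g\|_{L^2}\le C\|g\|^{2/3}\|g_x\|_{L^2}^{1/3}$ gives convergence in $L^2$. The bound in $L^6$ gives the other exponents.

It remains to prove (4.11). By (4.12) and (4.13), $\|f_\pm\|^2$ is the limit of
$$\sum_m\big\|R^{1/2}\big(C^{\pm\infty}_{s_{m+1}}-C^{\pm\infty}_{s_m}\big)\big\|_2^2$$
along finer and finer partitions of $[-\infty,\infty]$ which contain the points $2\operatorname{Re}k_j$.

We evaluate this column by column. The subspaces in Proposition 2.5 depend continuously on $s$, and are nested on each side of $s=2l$. At $s=\pm\infty$, the operators $C_s^{\pm\infty}$ are $b_+^{-1}-I$ and $b_-^{-1}-I$, in some order. By Pythagoras' theorem and dominated convergence, the limit is
$$\|R^{1/2}(b_+^{-1}-I-C_*)\|_2^2+\|R^{1/2}(b_-^{-1}-I-C_*)\|_2^2 ,$$
where the $l$-th column of $C_*$ is the value at $s=2l$. Thus $C_*=0$ for $t\to+\infty$, and $C_*=R^{-1}-I$ for $t\to-\infty$. Since $\|R^{1/2}A\|_2=\|b_\pm A\|_2$, we obtain (4.11). ∎

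**Corollary 4.4 (asymptotic stability of the lump).** *For every $(k,\gamma)$ there are $\delta,C>0$ with the following property. Let $u_0\in E\cap\mathcal X$ satisfy $\|u_0-Q_{k,\gamma}(0)\|<\delta$. Then there are $k',\gamma'$ and $f_\pm\in E\cap\mathcal X$ such that*
$$u(t)-Q_{k',\gamma'}(t)-W(t)f_\pm\to0\quad\text{in }\mathcal X\cap L^2\qquad(t\to\pm\infty),$$
*and*
$$|k'-k|+|\gamma'-\gamma|+\|f_\pm\|\le C\|u_0-Q_{k,\gamma}(0)\| .$$

*Proof.* By Proposition 3.4 and Theorem 3.2, all real data near the lump are generic with $N=1$. Their data $k_1,\gamma_1,b_\pm$ depend analytically on $u_0$, and equal $k,\gamma,I$ at the lump. Apply Theorem 4.3. ∎

**Remark 4.5.** Theorem 4.3 makes no claim for data which are not regular, or for which $d$ has a multiple zero. Some exceptional set is to be expected: multiple poles give rational solutions whose humps separate at a sublinear rate [VA], unlike the lumps in (4.10).

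## Appendix

For $u\in\mathcal D$ we have $S(u)=I+\sum_{n\ge1}i^nX_n(u)$, where
$$X_n(u)=\int_{y_1>\dots>y_n}V_u(y_1)\cdots V_u(y_n)\,dy_1\cdots dy_n .$$
The passage from $n=2$ to higher $n$ below follows the idea of Lyons' extension theorem [Ly].

**Proposition A.** *There are constants $M_n$ such that $\|X_n(u)\|_2\le M_n\|u\|^n$ for all $u\in\mathcal D$, and $\sum M_nz^n$ is entire.*

*Proof.* We have $M_1=1$. For $n=2$, consider
$$X_2(f,g)=\iint_{y_1>y_2}V_f(y_1)V_g(y_2)\,dy_1dy_2,\qquad f,g\in\mathcal D .$$
Its coefficient in the expansion (2.1) is bounded with compact support, so it lies in $\mathfrak g$. By splitting, we may assume that each function has frequencies $\xi$ of a single sign.

*Equal signs.* Normalize $\|f\|=\|g\|=1$. Bisect $\mathbb R$ repeatedly into halves of equal mass for the measure $J\mapsto\|1_Jf\|^2+\|1_Jg\|^2$. Let $J^l$ and $J^r$ be the left and right halves of $J$. Then
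$$X_2(f,g)=\sum_{m\ge0}\ \sum_{J\text{ of level }m}X(1_{J^r}f)X(1_{J^l}g).$$
The series converges in operator norm, because the finite measure $(\|V_f\|+\|V_g\|)\,dy$ is absolutely continuous with respect to the one being bisected.

Each of the $2^m$ terms of level $m$ has Hilbert–Schmidt norm at most $2^{-m}$. These terms lie in the mutually orthogonal algebras $\mathfrak g_J^\pm$. Hence $\|X_2(f,g)\|_2\le\sum_m2^{-m/2}<4$.

*Arbitrary signs.* For $h\in\mathcal D$, also of a single sign, define
$$\Theta_\pm(f,g,h)=\pi\iint_{\pm v_1\wedge v_2>0}a_f(v_1)a_g(v_2)a_h(-v_1-v_2)e^{-iv_1\wedge v_2}\,dv_1dv_2 .$$
When $v_1+v_2+v_3=0$, we have $v_1\wedge v_2=v_2\wedge v_3=v_3\wedge v_1$. So both forms are invariant under cyclic permutations. Their sum is $\operatorname{tr}X(f)X(g)X(h)$, which is at most $\|f\|\|g\|\|h\|$ in modulus.

Since $v_1\wedge v_2=\xi_1\xi_2(y_2-y_1)$, the number $\operatorname{tr}X_2(f,g)X(h)$ equals $\Theta_-$ if $f$ and $g$ have equal signs, and $\Theta_+$ otherwise. Two of the three functions have equal signs, and a cyclic permutation puts them first. The previous case therefore bounds $\Theta_-$, and hence $\Theta_+$, by $5\|f\|\|g\|\|h\|$. By duality, $M_2<\infty$.

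*The case $n\ge3$.* Let $\|u\|=1$, and bisect for the measure $\|1_Ju\|^2$. As before,
$$X_n(u)=\sum_{m\ge0}\ \sum_{J\text{ of level }m}\ \sum_{j=1}^{n-1}X_j(1_{J^r}u)X_{n-j}(1_{J^l}u).$$
By induction, the best constants are finite and satisfy
$$M_n\le\sum_{m\ge0}2^{m-(m+1)n/2}\sum_{j=1}^{n-1}M_jM_{n-j}\le4\cdot2^{-n/2}\sum_{j=1}^{n-1}M_jM_{n-j}.$$
Comparison with the Catalan recursion shows that $M(z)=\sum M_nz^n$ has a positive radius of convergence $r$. Coefficientwise,
$$M(z)\le z+M_2z^2+4M(z/\sqrt2)^2 .$$
Hence $r\ge\sqrt2\,r$, and so $r=\infty$. ∎
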